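\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\usepackage[centering]{geometry}

\title{The Wasserstein distance from a long geodesic to the volume measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\dd}{\, d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\begin{abstract}
We determine the exact asymptotics of the quadratic Wasserstein distance between a random geodesic of length $T$ and the volume measure, on every closed negatively curved manifold. On a surface, the squared distance has size $1/T$ and a limit law. In dimension three it is asymptotic to $\vol(M)\log T/(4\pi T)$, an Ajtai--Koml\'os--Tusn\'ady law for a deterministic flow. In dimension $d\geq 4$ it is asymptotic to $c_d(\vol(M)/T)^{2/(d-1)}$, where $c_d$ is the transport cost of the Poisson line process. On hyperbolic manifolds of dimension at least three, the same asymptotics hold for almost all closed geodesics.
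\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\geq 2$ and negative sectional curvature. Write $\rho$ for its distance, $V$ for its volume, and $m:=\vol/V$. A unit tangent vector chosen according to the Liouville measure determines a random geodesic $\gamma:\R\to M$. By ergodicity, the occupation measure
\begin{equation*}
    \mu_T := \frac{1}{T}\int_0^T \delta_{\gamma(t)}\dd t
\end{equation*}
converges almost surely to $m$. For one smooth test function, the error is described by the central limit theorem of Sinai and Ratner \cite{Rat}. A measure of the error which sees all scales at once is the Wasserstein distance,
\begin{equation*}
    W_2(\mu,\mu')^2 := \inf_q \int \rho(x,y)^2 \dd q(x,y),
\end{equation*}
where $q$ runs over the couplings of $\mu$ and $\mu'$. We consider the problem of finding the asymptotic behavior of $W_2(\mu_T,m)$.

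For $n$ independent points this is the optimal matching problem. Ajtai, Koml\'os, and Tusn\'ady \cite{AKT} discovered that dimension two is critical, with a squared distance of order $\log n/n$. The constant $1/(4\pi)$ was predicted in \cite{CLPS} and proved by Ambrosio, Stra, and Trevisan \cite{AST}. For elliptic diffusions the critical dimension is four, by work of Wang and Zhu \cite{WZ}, and the constant there was found by Trevisan, Wang, and Zhu \cite{TWZ}. Above the critical dimension, Mariani and Trevisan \cite{MT} bounded the cost for Brownian motion on a torus in terms of Brownian interlacements. The order of magnitude for fractional Brownian motion was obtained in \cite{HMT}. There are also general upper bounds for dependent samples and ergodic processes, such as those of Borda \cite{Bor} and of Pag\`es and Panloup \cite{PP}.

These sharp results use independence, the Markov property, or Gaussianity. A geodesic is determined by an arbitrarily short piece of itself, and as far as we know the problem has remained open in this case, even in constant curvature. We solve it in every dimension. Theorem \ref{low_thm} treats $d=2$ and $d=3$, and shows that the critical dimension is three. Theorem \ref{high_thm} treats $d\geq 4$, where a random geodesic turns out to be within a constant factor of the best curve of its length. For $d\geq 3$ the leading term depends on the metric only through $V$. Theorem \ref{closed_thm} transfers the results to closed geodesics, and the following is its critical case. Here $\mu_{\mathcal C}$ denotes normalized arc length on $\mathcal C$.

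\begin{corollary}\label{main_cor}
    Let $M$ be a closed hyperbolic $3$-manifold and let $\eps>0$. As $T\to\infty$, a proportion $1-o(1)$ of the primitive closed geodesics $\mathcal C$ of length $L\leq T$ satisfy
    \begin{equation*}
        \left| \frac{L}{\log L}\, W_2(\mu_{\mathcal C},m)^2 - \frac{V}{4\pi}\right| \leq \eps.
    \end{equation*}
\end{corollary}

The basic input is the variance of $\mu_T$ at a small scale. Its main term comes from single passages of the geodesic through a small ball. Returns after a moderate time are controlled by counting in the universal cover, and later returns by mixing. De Faveri \cite[Theorem 1]{dF} used this decomposition for random geodesic segments on the modular surface, and Lemma \ref{variance_lemma} carries it out in variable curvature and any dimension.

For $d\leq 3$ we then linearize the transport problem as in \cite{CLPS, AST}. We arrange the argument so that fourth moments suffice, in place of uniform concentration of the smoothed measure. For $d\geq 4$ linearization fails, because the cost comes from the scale at which individual strands are visible. At that scale the geodesic looks like a Poisson line process, as Athreya, Lalley, Sapir, and Wroten \cite{ALSW} showed for hyperbolic surfaces. We compare the cost with that of stationary couplings, in the sense of Huesmann and Sturm \cite{HS}. The variance bound lets us glue local couplings, in the manner of Goldman and Trevisan \cite{GT}.

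\section{Background and notation}

Implied constants, and the positive constants $c,C,\sigma$, may depend on $M$. Norms of functions on $M$ are taken with respect to $m$. Fix $t_0\in(0,1]$ smaller than half the injectivity radius.

\subsection{Geodesic flow}

Let $g_t$ be the geodesic flow on the unit tangent bundle $SM$. We write $\P$ and $\E$ for the Liouville probability measure and its integral, and view functions on $M$ as functions on $SM$. The process $\gamma$ is stationary and reversible. Since its segments of length $t_0$ are minimizing,
\begin{equation}\label{time_eq}
    |\{t\in[0,1] : \rho(\gamma(t),x)\leq r\}| \ll r \qquad (x\in M,\ r>0).
\end{equation}
The norm $\norm{\cdot}_{\Lip}$ includes the supremum norm. We use the following theorem, due to Liverani \cite{Liv} for $k=2$. The passage to all $k$ is due to Dolgopyat \cite{Dol}; see also \cite[Appendix A]{DFL}.

\begin{lemma}[Exponential mixing of all orders]\label{mixing_lemma}
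    For each $k\geq 2$ there is $\sigma>0$ such that for Lipschitz functions $F_1,\dots,F_k$ on $SM$,
    \begin{equation*}
        \E\prod_{i=1}^k F_i\circ g_{t_i} - \prod_{i=1}^k \E F_i \ll_k e^{-\sigma \min_{i\neq j}|t_i-t_j|}\prod_{i=1}^k \norm{F_i}_{\Lip}.
    \end{equation*}
\end{lemma}

\subsection{The heat kernel}

Let $\Delta\geq 0$ be the Laplacian. Let $\phi_1,\phi_2,\dots$ be a real orthonormal basis of eigenfunctions for the functions of mean zero, with eigenvalues $\lambda_j>0$. Let $p_s(x,y)$ be the heat kernel with respect to $m$. For derivatives of total order $j\leq 2$ we have the standard bounds
\begin{equation}\label{heat_eq}
    \nabla^j p_s \ll s^{-\frac{d+j}{2}}e^{-c\rho^2/s} \quad (s\leq 1), \qquad \nabla^j(p_s-1)\ll e^{-cs}\quad (s\geq 1).
\end{equation}
For $s\leq 1$ and $\rho=\rho(x,y)\leq t_0$ we also have
\begin{equation}\label{parametrix_eq}
    p_s(x,y) = V(4\pi s)^{-\frac d2}e^{-\rho^2/(4s)}\left(1+O(s+\rho^2)\right)+O(1).
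\end{equation}

Put $G_s:=\int_s^\infty (p_{s'}-1)\dd s'$, and define
\begin{equation*}
    f_s(x):=\int p_s(x,y)\dd\mu_T(y), \qquad u_s(x):=\int G_s(x,y)\dd\mu_T(y),
\end{equation*}
so that $\Delta u_s=f_s-1$. With $D(s):=\norm{f_{s/2}-1}_2^2=\iint (p_s-1)\dd\mu_T\dd\mu_T$, the energy of $u_s$ is
\begin{equation}\label{energy_eq}
    \En(s):=\norm{\nabla u_s}_2^2=\int_{2s}^\infty D(s')\dd s' = \sum_{j\geq 1}\frac{e^{-2s\lambda_j}}{\lambda_j}\left(\int\phi_j\dd\mu_T\right)^2.
\end{equation}

\subsection{Optimal transport}

We use $W_2$ for any two measures of the same finite mass. It satisfies the triangle inequality, and $W_2^2$ is subadditive under sums of pairs of measures. By \eqref{heat_eq},
\begin{equation}\label{smoothing_eq}
    W_2(\mu_T,f_sm)^2\ll s.
\end{equation}
For continuous $\varphi$, put $\varphi^c(x):=\sup_y\left(\varphi(y)-\frac12\rho(x,y)^2\right)$. Integration against a coupling gives
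\begin{equation}\label{dual_eq}
    \tfrac12 W_2(\mu_T,m)^2\geq \int\varphi\dd\mu_T-\int\varphi^c\dd m.
\end{equation}

Now let $(\Omega,\omega)$ be either $(M,m)$ or a convex body with Lebesgue measure. Let $\norm{F}_{-1}$ be the supremum of $\int F\psi\dd\omega$ over $\psi$ of mean zero with $\int|\nabla\psi|^2\dd\omega\leq 1$. This seminorm vanishes on constants.

\begin{lemma}[Linear bounds for transport \cite{AST, Pey}]\label{transport_lemma}
    Let $f\geq 0$ be bounded with mean $1$, and let $\Delta u=f-1$, with the Neumann condition if there is a boundary. Then
    \begin{equation}\label{peyre_eq}
        W_2(f\omega,\omega)^2\leq 4\norm{f-1}_{-1}^2,
    \end{equation}
    and for $0<\eps<1$,
    \begin{equation}\label{moser_eq}
        W_2(f\omega,\omega)^2\leq \frac{1+\eps}{1-\eps}\int|\nabla u|^2\dd\omega+\frac4\eps\int_{\{f<1-\eps\}}|\nabla u|^2\dd\omega.
    \end{equation}
\end{lemma}

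\begin{proof}
Let $\theta(\tau):=1-(1-\tau)^{1+\eps}$. The densities $1-\theta+\theta f$ solve the continuity equation with flux $\theta'\nabla u$. The Benamou--Brenier inequality therefore gives
\begin{equation*}
    W_2(f\omega,\omega)^2\leq\int|\nabla u|^2\int_0^1\frac{\theta'(\tau)^2}{1-\theta+\theta f}\dd\tau\dd\omega.
\end{equation*}
We have $\int_0^1\theta'^2\leq 1+\eps$ and $\int_0^1\theta'^2/(1-\theta)=(1+\eps)^2/\eps$. This proves \eqref{moser_eq}, and the choice $\eps=1$ proves \eqref{peyre_eq}.
\end{proof}

Suppose that $\Omega$ is divided into cells which are uniformly bi-Lipschitz to cubes of side $r$, and that $F$ has mean zero on each cell. The Poincar\'e inequality on the cells gives
\begin{equation}\label{poincare_eq}
    \norm{F}_{-1}\ll r\norm{F}_2.
\end{equation}

\section{Estimates for correlations along the geodesic}

\subsection{Returns}

Lemma \ref{mixing_lemma} is useless for a function concentrated at scale $r$ until a time of order $\log(1/r)$ has passed. The next lemma covers the earlier times.

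\begin{lemma}[Bounds for returns]\label{return_lemma}
    For $x\in M$, $\tau\geq t_0$, and measurable $f\geq 0$,
    \begin{equation}\label{return_eq}
        \int_\tau^{\tau+1}\E\left(f(\gamma(t))\mid\gamma(0)=x\right)\dd t\ll\norm{f}_1.
    \end{equation}
    Moreover, for measurable $f$ and $h$,
    \begin{equation}\label{short_eq}
        \int_{-t_0}^{t_0}\E\left|h(\gamma(0))f(\gamma(t))\right|\dd t\ll I(f,h):=\iint\frac{|f(y)h(z)|}{\rho(y,z)^{d-1}}\dd m(y)\dd m(z).
    \end{equation}
\end{lemma}

\begin{proof}
Polar coordinates give \eqref{short_eq}. For \eqref{return_eq} we work in the universal cover, whose curvature lies in some interval $[-b^2,-a^2]$ with $a>0$. Let $J$ be the volume density in polar coordinates about a lift $\widetilde x$ of $x$. We claim that $|\nabla\log J|\ll 1$ at every distance $t\geq 1$ from $\widetilde x$. This is the usual bounded distortion property, and we recall the argument.

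Use a parallel orthonormal frame along a geodesic from $\widetilde x$. The shape operator $U(s)$ of the sphere of radius $s$ satisfies
\begin{equation*}
    (\log J)'=\tr U,\qquad U'+U^2+R=0,\qquad a\leq U\leq b\coth(bs),\qquad U=s^{-1}+O(s)\ \text{ as } s\to0,
\end{equation*}
where $R$ is the curvature matrix. This bounds the radial derivative. Now vary the geodesic through an orthogonal Jacobi field $Y$ with $Y(0)=0$ and $|Y(t)|=1$, and denote the variation by a dot. Comparison gives $|Y(s)|\leq\sinh(as)/\sinh(at)$, and $Y'=UY$. Hence $|Y(s)|+|Y'(s)|\ll e^{-a(t-s)}$ for $s\leq t$.

We may choose the frames so that their covariant variation at time $s$ is $\ll|Y'(0)|+\int_0^s|Y|$. The curvature tensor has bounded derivative, so $\dot R(s)\ll e^{-a(t-s)}$. We have $\dot U'=-U\dot U-\dot UU-\dot R$ with $\dot U(0^+)=0$ and $U\geq 0$, and therefore
\begin{equation*}
    \|\dot U(s)\|\leq\int_0^s\|\dot R\|\ll e^{-a(t-s)}.
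\end{equation*}
The variation of $\log J$ is $\int_0^t\tr\dot U\ll 1$, which proves the claim.

Let $\Gamma$ be the deck group and let $\mathcal F$ be a fundamental domain of finite diameter $D_0$. The left side of \eqref{return_eq} is a constant times
\begin{equation*}
    \int_{\mathcal F}f(y)\sum_{\substack{\alpha\in\Gamma\\ \tau\leq\rho(\widetilde x,\alpha y)\leq\tau+1}}\frac{1}{J(\alpha y)}\dd\vol(y).
\end{equation*}
If $\tau\leq D_0+2$, the sum has boundedly many terms, each at most $t_0^{1-d}$. Otherwise the claim gives $1/J(\alpha y)\ll\int_{\alpha\mathcal F}J^{-1}\dd\vol$. The sum is then bounded by a constant times the integral of $1/J$ over a shell of width $2D_0+1$ about $\widetilde x$, which is $O(1)$.
\end{proof}

\subsection{Cumulants}

We write $\cum$ for the joint cumulant. The clustering argument below is taken from Bj\"orklund and Gorodnik \cite{BG}.

\begin{lemma}[Decay of cumulants]\label{cumulant_lemma}
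    Given $k\geq 2$ and $A\geq 1$, there is $C$ with the following property. If $T\geq 2$, $\norm{F_i}_{\Lip}\leq T^A$, and $\max|t_i-t_j|\geq C\log T$, then
    \begin{equation*}
        \cum(F_1\circ g_{t_1},\dots,F_k\circ g_{t_k})\ll_{k,A}T^{-A}.
    \end{equation*}
\end{lemma}

\begin{proof}
Set $\beta_0:=0$ and $\beta_{i+1}:=C_1(\beta_i+\log T)$, with $C_1$ large. There are $k-1$ gaps between consecutive times, so for some $0\leq i<k$ no gap lies in $(\beta_i,\beta_{i+1}]$. Cut the times into clusters at the gaps exceeding $\beta_{i+1}$. If $C$ is large, there are at least two clusters.

A product of functions from one cluster, shifted back by the first time of that cluster, has Lipschitz norm $\ll T^{kA}e^{O(\beta_i)}$. By Lemma \ref{mixing_lemma}, the expected product of any subset of our variables thus factors over the clusters with error $O(T^{-(k+1)A})$, once $C_1$ is large enough. The cumulant is a polynomial in these moments, and it vanishes when they factor exactly. Each variable is bounded by $T^A$, so the result follows.
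\end{proof}

\subsection{The variance at a small scale}

\begin{lemma}[Variance of the smoothed measure]\label{variance_lemma}
    For $T\geq 1$ and $0<s\leq 1$,
    \begin{equation*}
        T\,\E D(s)=V(4\pi s)^{-\frac{d-1}{2}}\left(1+O(\sqrt s)\right)+O\left(\log\frac2s\right).
    \end{equation*}
    For $s\geq 1$ we have $T\,\E D(s)\ll e^{-cs}$.
\end{lemma}

\begin{proof}
By stationarity,
\begin{equation*}
    T\,\E D(s)=\int_{-T}^T\left(1-\frac{|t|}{T}\right)k_s(t)\dd t,\qquad k_s(t):=\E\, p_s(\gamma(0),\gamma(t))-1.
\end{equation*}
For $|t|\leq t_0$ we have $\rho(\gamma(0),\gamma(t))=|t|$, and \eqref{parametrix_eq} gives the main term with an acceptable error. By \eqref{return_eq} with $f=p_s(x,\cdot)$, the range $t_0\leq|t|\leq C\log(2/s)$ contributes $O(\log(2/s))$. Finally, the semigroup property, \eqref{heat_eq}, and Lemma \ref{mixing_lemma} give
\begin{equation*}
    k_s(t)=\int\Cov\left(p_{s/2}(z,\gamma(0)),\,p_{s/2}(z,\gamma(t))\right)\dd m(z)\ll s^{-d-1}e^{-\sigma|t|}.
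\end{equation*}
This handles the remaining range if $C$ is large. For $s\geq 1$ the same identity gives $k_s(t)\ll e^{-cs-\sigma|t|}$.
\end{proof}

\section{Transport in dimensions two and three}

\subsection{Heuristics}

The geodesic crosses a ball of radius $r$ about $Tr^{d-1}$ times. The density of $\mu_T$ at that scale therefore has variance about $1/(Tr^{d-1})$, and removing this fluctuation should cost $r^2/(Tr^{d-1})=r^{3-d}/T$. We sum over dyadic $r$ between $T^{-1/(d-1)}$ and $1$. The largest scales dominate when $d=2$, all scales contribute equally when $d=3$, and the smallest dominate when $d\geq 4$.

\subsection{The asymptotic formulas}

Let $(Z_j)_{j\geq 1}$ be centered and jointly Gaussian, with
\begin{equation*}
    \E Z_iZ_j=\int_\R\E\,\phi_i(\gamma(0))\phi_j(\gamma(t))\dd t.
\end{equation*}

\begin{theorem}\label{low_thm}
    If $d=2$, then $\sum_j Z_j^2/\lambda_j$ has finite positive mean, and as $T\to\infty$,
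    \begin{equation*}
        T\,W_2(\mu_T,m)^2\longrightarrow\sum_{j\geq 1}\frac{Z_j^2}{\lambda_j}
    \end{equation*}
    in distribution, with convergence of the means. If $d=3$, then
    \begin{equation*}
        \frac{T}{\log T}\,W_2(\mu_T,m)^2\longrightarrow\frac{V}{4\pi}\qquad\text{in }L^1(\P).
    \end{equation*}
\end{theorem}

\begin{remark}
    On a hyperbolic surface, averaging over circles acts diagonally on the $\phi_j$, so the $Z_j$ are independent. With $\lambda_j=\frac14+r_j^2$, their variances are the classical variances of the geodesic flow (see \cite{LS}), namely
    \begin{equation*}
        \E Z_j^2=\frac{\Gamma\left(\frac14+\frac{ir_j}{2}\right)^2\Gamma\left(\frac14-\frac{ir_j}{2}\right)^2}{2\pi\,\Gamma\left(\frac12+ir_j\right)\Gamma\left(\frac12-ir_j\right)}.
    \end{equation*}
\end{remark}

For the rest of this section $d\leq 3$ and $T$ is large. Set
\begin{equation*}
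    (a_T,s_0,s_1):=
    \begin{cases}
        \left(T^{-1},\ T^{-3/2},\ T^{-3/2}\right)&\text{if }d=2,\\
        \left(T^{-1}\log T,\ T^{-1}(\log T)^{1/2},\ T^{-1}(\log T)^4\right)&\text{if }d=3.
    \end{cases}
\end{equation*}
Then $s_0=o(a_T)$. By Lemma \ref{variance_lemma} and \eqref{energy_eq},
\begin{equation}\label{basic_eq}
    \E\norm{f_{s_i}-1}_2^2=o(1)\quad(i=0,1),\qquad\E\En(s_0)\ll a_T,\qquad\E\left(\En(s_0)-\En(s_1)\right)=o(a_T).
\end{equation}

\subsection{Auxiliary results}

\begin{lemma}[Fourth moments of the gradient]\label{gradient_lemma}
    We have $\E\norm{\nabla u_{s_1}}_4^4\ll a_T^2$ and $\Var\En(s_1)\ll T^{-2}$.
\end{lemma}

\begin{proof}
Write $s=s_1$. For a unit vector $e\in T_xM$, let $h(y):=\partial_eG_s(x,y)$, so that $\partial_eu_s(x)=T^{-1}\int_0^Th(\gamma(t))\dd t$. The function $h$ has mean zero, and \eqref{heat_eq} gives
\begin{equation*}
    |h(y)|\ll(\rho(x,y)+\sqrt s)^{1-d},\qquad\norm{h}_1\ll 1,\qquad\norm{h}_{\Lip}\ll s^{-d/2}.
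\end{equation*}
Let $h'$ correspond to a second pair $(x',e')$. We first show that
\begin{equation}\label{cov_eq}
    T\left|\E\,\partial_eu_s(x)\,\partial_{e'}u_s(x')\right|\ll
    \begin{cases}
        1&\text{if }d=2,\\
        \log\left(2+\frac{1}{\rho(x,x')+\sqrt s}\right)&\text{if }d=3.
    \end{cases}
\end{equation}
The left side is at most $\int_\R|\E\,h(\gamma(0))h'(\gamma(t))|\dd t$, and the range $|t|\leq t_0$ contributes $O(I(h,h'))$. The integral $\int|h(y)|\rho(y,z)^{1-d}\dd m(y)$ is $\ll\log(2+1/\rho(x,z))$ for $d=2$, and $\ll(\rho(x,z)+\sqrt s)^{-1}$ for $d=3$. Integrating against $|h'(z)|$ shows that $I(h,h')$ satisfies the bound in \eqref{cov_eq}.

On the range $t_0+n\leq|t|\leq t_0+n+1$, replace $s$ by $\max(s,e^{-\delta n})$ in $h$ and $h'$, where $\delta>0$ is small. This changes both functions by $O(e^{-\delta n/2})$ in $L^1$. By \eqref{return_eq}, it changes the contribution of the range by the same order. For the modified functions, Lemma \ref{mixing_lemma} gives $O(e^{d\delta n-\sigma n})$. Summing over $n\geq 0$ proves \eqref{cov_eq}.

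Next consider the joint cumulant of four derivatives of $u_s$, at arbitrary points. Let $H:=\int_0^1|h(\gamma(t))|\dd t$. Lemma \ref{return_lemma} gives $\E H^2\ll\log T$. By \eqref{time_eq}, we have $H\ll\log T$ for $d=2$ and $H\ll s^{-1/2}$ for $d=3$. In both cases
\begin{equation*}
    \E H^4\ll T(\log T)^{-3}.
\end{equation*}
Divide $[0,T]$ into $\lceil T\rceil$ equal intervals and expand the cumulant multilinearly. Lemma \ref{cumulant_lemma} disposes of all but $O(T\log^3T)$ quadruples of intervals. By H\"older's inequality, each remaining quadruple contributes $O(T^{-4}\cdot T(\log T)^{-3})$. The cumulant is therefore $O(T^{-2})$.

For centered variables $X$ and $X'$ we have
\begin{equation*}
    \Cov(X^2,X'^2)=2(\E XX')^2+\cum(X,X,X',X').
\end{equation*}
Taking $X=X'=\partial_eu_s(x)$ gives the first claim. Summing over orthonormal bases and integrating over $x$ and $x'$ gives the second, since $\log(2+1/\rho)$ is square integrable.
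\end{proof}

Let $\mathcal M$ be the centered Hardy--Littlewood maximal operator on $M$, taken over all radii. We need two standard pointwise forms of the Sobolev inequality.

\begin{lemma}[Pointwise Taylor bounds]\label{taylor_lemma}
    For smooth $\varphi$, put $g:=\mathcal M(|\nabla\varphi|^{7/2})^{2/7}$ and $w:=\mathcal M(|\nabla^2\varphi|^2+|\nabla\varphi|^2)^{1/2}$. For all $x,y\in M$, with $r:=\rho(x,y)$,
    \begin{equation*}
        \varphi(y)-\varphi(x)\leq\min\left\{Cg(x)r,\ |\nabla\varphi(x)|\,r+Cw(x)r^2\right\}.
    \end{equation*}
\end{lemma}

\begin{proof}
If $r\geq t_0/2$, both bounds follow from the Sobolev embeddings on $M$, because a maximal function dominates the global average. Otherwise use normal coordinates at $x$. The first bound is Morrey's inequality on the ball of radius $2r$, as $7/2>d$.

For the second, let $\psi$ be $\varphi$ minus its linear Taylor polynomial at $x$. By the Poincar\'e inequality, the averages of $\nabla\psi$ over the balls of radii $r'$ and $r'/2$ differ by $O(r'w(x))$. These averages tend to zero with $r'$, so the average over the ball of radius $2r$ is $O(rw(x))$. The Sobolev--Poincar\'e inequality gives the same bound for the normalized $L^6$ norm of $\nabla\psi$ on that ball. Morrey's inequality now yields $\psi(y)\ll r^2w(x)$.
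\end{proof}

\subsection{The proof of Theorem \ref{low_thm}}

We show that
\begin{equation}\label{linear_eq}
    \E\left|W_2(\mu_T,m)^2-\En(s_1)\right|=o(a_T).
\end{equation}
By Lemma \ref{gradient_lemma} and Cauchy--Schwarz, any random set $B\subset M$ with $\E\,m(B)=o(1)$ satisfies
\begin{equation}\label{ui_eq}
    \E\int_B|\nabla u_{s_1}|^2\dd m=o(a_T).
\end{equation}
Fix $0<\eps<1/2$.

For the upper bound take $B:=\{f_{s_0}<1-\eps\}$, which has expected measure $o(1)$ by \eqref{basic_eq}. The spectral expansion shows that $\norm{\nabla(u_{s_0}-u_{s_1})}_2^2\leq\En(s_0)-\En(s_1)$, so \eqref{ui_eq} holds for $u_{s_0}$ as well. Combining \eqref{smoothing_eq}, \eqref{moser_eq}, and \eqref{basic_eq}, we obtain
\begin{equation*}
    W_2(\mu_T,m)^2\leq(1+O(\eps))\En(s_1)+X,\qquad\E|X|=o(a_T).
\end{equation*}

For the lower bound take $\varphi:=u_{s_1}$, and let $B:=\{Cw>\eps/2\}$ in the notation of Lemma \ref{taylor_lemma}. The weak maximal inequality and elliptic regularity give $m(B)\ll\eps^{-2}\norm{f_{s_1}-1}_2^2$, so $\E\,m(B)=o(1)$. The strong maximal inequality gives $\norm{g}_4\ll\norm{\nabla\varphi}_4$, and hence $\E\int_Bg^2\dd m=o(a_T)$. By Lemma \ref{taylor_lemma},
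\begin{equation*}
    \varphi^c-\varphi\leq\frac{|\nabla\varphi|^2}{2(1-\eps)}\quad\text{outside }B,\qquad\varphi^c-\varphi\leq\frac{C^2g^2}{2}\quad\text{on }B.
\end{equation*}
Also $\int\varphi\dd m=0$ and $\int\varphi\dd\mu_T=\En(s_1/2)\geq\En(s_1)$. Thus \eqref{dual_eq} gives
\begin{equation*}
    W_2(\mu_T,m)^2\geq\left(2-\frac{1}{1-\eps}\right)\En(s_1)-C^2\int_Bg^2\dd m.
\end{equation*}
Since $\eps$ is arbitrary, \eqref{linear_eq} follows.

If $d=3$, then Lemma \ref{variance_lemma} and \eqref{energy_eq} give
\begin{equation*}
    \E\En(s_1)=\frac{V}{4\pi T}\left(\log\frac{1}{s_1}+O(1)\right)\sim\frac{V\log T}{4\pi T}.
\end{equation*}
The standard deviation of $\En(s_1)$ is $O(1/T)$ by Lemma \ref{gradient_lemma}, so the theorem follows in this case.

If $d=2$, let $Z_{j,T}:=T^{1/2}\int\phi_j\dd\mu_T$. By Lemma \ref{mixing_lemma}, the covariances of these variables converge to those of the $Z_j$, and $\E Z_{j,T}^2$ is bounded by a polynomial in $\lambda_j$. By Lemma \ref{cumulant_lemma}, their joint cumulants of order $k\geq 3$ are $\ll T^{1-k/2}(\log T)^{k-1}$. Hence any finitely many of the $Z_{j,T}$ converge jointly to the corresponding $Z_j$.

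For fixed $s$, it follows from \eqref{energy_eq} that $T\En(s)$ converges to $\sum_je^{-2s\lambda_j}Z_j^2/\lambda_j$ in distribution, with convergence of the means. Lemma \ref{variance_lemma} shows that this mean is positive and bounded uniformly in small $s$. It also shows that $T\,\E|\En(s_1)-\En(s)|\ll\sqrt s$ for $s_1\leq s\leq 1/2$. Letting $s\to0$ and using \eqref{linear_eq} completes the proof. \qed

\section{Transport in dimension at least four}

\subsection{The Poisson line model}

Throughout this section $d\geq 4$. Let $\Lambda$ be the isometry-invariant measure on the lines of $\R^d$, normalized by $\int(\int_L\varphi)\dd\Lambda(L)=\int_{\R^d}\varphi$. Let $\eta$ be the sum of the arc length measures on the lines of a Poisson process of intensity $\Lambda$. The $k$-th cumulant of $\int\varphi\dd\eta$ is
\begin{equation}\label{poisson_cum_eq}
    \int\left(\int_L\varphi\right)^k\dd\Lambda(L)=\int_{\R^d}\int_{S^{d-1}}\varphi(y)\left(\int_\R\varphi(y+t\theta)\dd t\right)^{k-1}\dd\theta\dd y,
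\end{equation}
where $d\theta$ is the uniform probability measure. The measure of the set of lines meeting two given balls tends to zero as the balls move apart. Hence $\eta$ is mixing, and in particular ergodic, under translations.

A \emph{stationary coupling} is a random measure $q$ on $\R^d\times\R^d$ whose law is invariant under diagonal translations, whose first marginal has the law of $\eta$, and whose second marginal is Lebesgue measure. Define
\begin{equation*}
    c_d:=\inf_q\ \E\int_{\R^d\times[0,1]^d}|x-y|^2\dd q(x,y).
\end{equation*}
With positive probability no line passes within distance $1$ of the unit cube, so $c_d>0$.

\begin{theorem}\label{high_thm}
    If $d\geq 4$, then $c_d<\infty$, and as $T\to\infty$,
    \begin{equation*}
        \left(\frac TV\right)^{\frac{2}{d-1}}W_2(\mu_T,m)^2\longrightarrow c_d\qquad\text{in }L^1(\P).
    \end{equation*}
\end{theorem}

\begin{remark}
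    For $r\leq 1\leq T$, the $r$-neighborhood of any curve of length $T$ has volume $O(Tr^{d-1})$. Every probability measure on such a curve is therefore at distance $\gg T^{-1/(d-1)}$ from $m$.
\end{remark}

Put $\ell:=(V/T)^{1/(d-1)}$, and let $M_T$ be $M$ with all distances divided by $\ell$. On $M_T$, let $\vol_T$ be the volume measure and let $\eta_T$ be arc length on $\gamma([0,T])$. Both have total mass $T/\ell=V/\ell^d$. The quantity in Theorem \ref{high_thm} is the cost per unit volume,
\begin{equation*}
    Y_T:=\frac{W_2(\mu_T,m)^2}{\ell^2}=\frac{W_2(\eta_T,\vol_T)^2}{\vol_T(M_T)}.
\end{equation*}

\subsection{The local limit}

\begin{lemma}[Convergence to Poisson lines]\label{poisson_lemma}
    For each $T$, fix any point of $M_T$ and any normal coordinates at that point. In these coordinates $\eta_T$ converges in distribution to $\eta$, for the vague topology. The $\eta_T$-mass of a fixed ball has bounded second moment.
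\end{lemma}

\begin{proof}
Let $\varphi\in C^1_c(\R^d)$. Then $\int\varphi\dd\eta_T=\int_0^TF(\gamma(t))\dd t$, where $F$ equals $\ell^{-1}\varphi$ in the given coordinates. We have $\norm{F}_1\ll\ell^{d-1}\ll1/T$ and $\norm{F}_{\Lip}\ll\ell^{-2}$. By \eqref{time_eq}, the integral of $|F(\gamma(t))|$ over any unit interval is $O(1)$.

The $k$-th cumulant of $\int\varphi\dd\eta_T$ is the integral of $\cum(F(\gamma(t_1)),\dots,F(\gamma(t_k)))$ over $[0,T]^k$. By Lemma \ref{cumulant_lemma} we may restrict to $\max|t_i-t_j|\leq C\log T$. Expand the cumulant in moments. In a product of $j\geq 2$ moments, integrate out all but one time in each moment using the bound on unit intervals. The total contribution of such a product is $\ll T(\log T)^{k-1}\norm{F}_1^j=o(1)$.

There remains the term $\E\prod_iF(\gamma(t_i))$. If $|t_i-t_1|>t_0$ for some $i$, we integrate out the other times in the same way and apply \eqref{return_eq}. This gives $O(T(\log T)^{k-1}\norm{F}_1^2)=o(1)$. The $k$-th cumulant is therefore
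\begin{equation*}
    T\,\E\left[F(\gamma(0))\left(\int_{-t_0}^{t_0}F(\gamma(t))\dd t\right)^{k-1}\right]+o(1).
\end{equation*}
The metric of $M_T$ tends smoothly to the Euclidean metric on bounded sets, and $T\ell^{d-1}=V$. So this expression tends to \eqref{poisson_cum_eq}. The limit law is compound Poisson with bounded jumps, and is determined by its moments. As $\varphi$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Bounds for the large scales}

Take a smooth triangulation of $M$, and cut each simplex into $d+1$ pieces according to the largest barycentric coordinate. This divides $M$ into the images of finitely many smooth embeddings $\psi_a:[0,1]^d\to M$. Let $\mathcal D_k$ be the partition into images of dyadic cubes of side $2^{-k}$. Let $h_k$ be the function equal to $\mu_T(Q)/m(Q)$ on each $Q\in\mathcal D_k$. The boundaries of the cells are almost surely $\mu_T$-null.

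\begin{lemma}\label{coarse_lemma}
    If $2^{-k}=R\ell$ with $R\geq 1$, then
    \begin{equation*}
        \ell^{-2}\,\E W_2(h_km,m)^2\ll R^{3-d}+o(1).
    \end{equation*}
    In particular $\E Y_T\ll 1$.
\end{lemma}

\begin{proof}
Let $j\leq k$ and $Q\in\mathcal D_j$. Then
\begin{equation*}
    \Var\mu_T(Q)\ll T^{-1}\left(2^{-j(d+1)}+2^{-2jd}\log T\right).
\end{equation*}
Indeed, the first term comes from \eqref{short_eq}, and the second from \eqref{return_eq} for $t_0\leq|t|\leq C\log T$. Later times are negligible by Lemma \ref{mixing_lemma}, after approximating the indicator of $Q$ within $T^{-10}$ in $L^2$ by a function of Lipschitz norm $T^{O(1)}$. It follows that $\E\norm{h_j-1}_2^2\ll T^{-1}(2^{j(d-1)}+\log T)$.

Put $h_{-1}:=1$. By \eqref{poincare_eq}, or the Poincar\'e inequality on $M$ when $j=0$, we have $\norm{h_j-h_{j-1}}_{-1}\ll2^{-j}\norm{h_j-1}_2$. Summing over $j\leq k$ in $L^2(\P)$ and using $d\geq 4$ gives
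\begin{equation*}
    \E\norm{h_k-1}_{-1}^2\ll T^{-1}\left(2^{k(d-3)}+\log T\right)\ll\ell^2\left(R^{3-d}+o(1)\right).
\end{equation*}
Now apply \eqref{peyre_eq}. For the last claim take $1\leq R<2$, and note that $W_2(\mu_T,h_km)\ll2^{-k}$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lower_lemma}
    Let $\mathcal A_T$ be events whose probabilities are bounded below by some $\delta>0$. Then
    \begin{equation*}
        \liminf_{T\to\infty}\E(Y_T\mid\mathcal A_T)\geq c_d.
    \end{equation*}
    The same holds along any sequence of $T$ tending to infinity. In particular $c_d<\infty$.
\end{lemma}

\begin{proof}
Condition on $\mathcal A_T$, and pass to a sequence realizing the lower limit, which is finite by Lemma \ref{coarse_lemma}. Let $q_T$ be the optimal coupling of $\eta_T$ and $\vol_T$. It is unique \cite{McC}, and hence depends measurably on the geodesic.

Choose $o\in M$ with law $m$, independently of the geodesic, and write $o=\psi_a(z)$. Define the chart
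\begin{equation*}
    \Psi_o(y):=\psi_a(z+\ell B_a(z)y),
\end{equation*}
where $B_a$ is the inverse square root of the metric tensor of $M$ in the coordinates $\psi_a$. With probability $1-o(1)$, this chart is defined on any fixed ball and agrees there with normal coordinates on $M_T$ up to $o(1)$ in $C^1$. Pull $q_T$ back by $\Psi_o\times\Psi_o$. The second marginal is locally at most $(1+o(1))\Leb$, so along a subsequence the pullbacks converge in distribution to a random measure $q$.

For fixed $y$, the law of $o':=\Psi_o(y)$ tends to $m$ in total variation, and $\Psi_{o'}^{-1}\circ\Psi_o$ tends to translation by $-y$. Therefore the law of $q$ is invariant under diagonal translations.

Fix a ball $E\subset\R^d$. Averaging over $o$ shows that the expected $q_T$-mass of the pairs at distance more than $K$ with an endpoint in $\Psi_o(E)$ is $O_{E,\delta}(K^{-2})$. Thus no mass escapes from either marginal in the limit. The second marginal of $q$ is Lebesgue measure, and the first is the limit of the pullbacks of $\eta_T$. By Lemma \ref{poisson_lemma}, the law of the first marginal is at most $\delta^{-1}$ times the law of $\eta$. It is also translation invariant, so by ergodicity it equals the law of $\eta$. Hence $q$ is a stationary coupling.

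Finally, let $\chi\geq 0$ be continuous and compactly supported, with integral $1$. Since $\Psi_o(y)$ is asymptotically uniform,
\begin{equation*}
    \E\int\min(|x-y|^2,K)\,\chi(y)\dd q(x,y)\leq\lim\E(Y_T\mid\mathcal A_T).
\end{equation*}
As $K\to\infty$, the left side tends to the cost of $q$, which is at least $c_d$.
\end{proof}

\subsection{Localization of a stationary coupling}

For a parallelepiped $\Pi\subset\R^d$, put $\kappa:=\eta(\Pi)/|\Pi|$ and
\begin{equation*}
    \mathcal W(\Pi):=\frac{1}{|\Pi|}\,\E\,W_2\left(\eta|_\Pi,\ \kappa\Leb|_\Pi\right)^2.
\end{equation*}
A stationary coupling carries mass across the boundary of $\Pi$. The next lemma shows that forbidding this has no cost in the limit.

\begin{lemma}\label{box_lemma}
    Let $\Pi=RA[0,1]^d$, with $A$ in a fixed compact subset of $\mathrm{GL}_d(\R)$. Then $\mathcal W(\Pi)\leq c_d+o(1)$ as $R\to\infty$, uniformly in $A$.
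\end{lemma}

\begin{proof}
Fix $0<\eps<1$ and a stationary coupling $q$ of cost at most $c_d+\eps$, and denote its first marginal by $\eta$. Write $dq=dq_y(x)\dd y$, and let $b(y):=\int(x-y)\dd q_y(x)$. This is a stationary square integrable vector field. By the mean ergodic theorem, its averages over large parallelepipeds of bounded eccentricity converge in $L^2$ to a translation-invariant random vector $\bar b$. Pushing $q$ forward by $(x,y)\mapsto(x,y+\bar b)$ gives a stationary coupling whose cost is smaller by $\E|\bar b|^2$. So we may assume that $\bar b=0$.

The measure $\E q$ is invariant under diagonal translations. Consequently, for $F\geq 0$ and Borel $E$,
\begin{equation}\label{mtp_eq}
    \E\int_{E\times\R^d}F(x-y)\dd q=|E|\cdot\E\int_{\R^d\times[0,1]^d}F(x-y)\dd q.
\end{equation}

Choose a smooth $\chi_0:\R^d\to[0,1]$, compactly supported in $(0,1)^d$, with integral at least $1-\eps$. Put $\chi(y):=\chi_0((RA)^{-1}y)$. Subdivide $\Pi$ dyadically into cells of diameter $\asymp1$, and let $S$ denote averaging over these cells. We move $\eta|_\Pi$ as follows.
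\begin{itemize}
    \item The part $\chi\eta$ is moved by the plan $\chi(x)\dd q(x,y)$. By \eqref{mtp_eq}, the expected cost is at most $(c_d+\eps)|\Pi|$.
    \item Any mass which this plan would send outside $\Pi$ is instead spread uniformly over $\Pi$. Such mass would travel a distance $\gg_\eps R$. By \eqref{mtp_eq} and the finiteness of the cost, its expected amount is $o(R^{d-2})$. The expected extra cost is $o(R^d)$.
    \item The part $(1-\chi)\eta|_\Pi$ is replaced by its image under $S$, at expected cost $O(\eps R^d)$.
\end{itemize}
Up to an additive constant, the resulting measure has density $F_1+F_2+F_3$ on $\Pi$, where
\begin{equation*}
    F_1:=S\left((1-\chi)(\eta-\Leb)\right),\qquad F_2:=\chi-S\chi,\qquad F_3(y):=\int(\chi(x)-\chi(y))\dd q_y(x).
\end{equation*}
We bound the seminorm $\norm{\cdot}_{-1}$ of each term on $\Pi$.

For $F_1$, \eqref{poisson_cum_eq} and Cauchy--Schwarz show that $\Var\int\varphi\dd\eta\leq r\int\varphi^2$ whenever $\varphi$ is supported in a set of diameter $r$. So the average of $F_1$ over the dyadic cells of diameter $r$ has expected squared $L^2$ norm $O(\eps r^{1-d}R^d)$. Summing \eqref{poincare_eq} over the dyadic scales $r\gg1$ gives
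\begin{equation*}
    \E\norm{F_1}_{-1}^2\ll\eps R^d\Bigl(\sum_rr^{\frac{3-d}{2}}\Bigr)^2\ll\eps R^d.
\end{equation*}

For $F_2$, \eqref{poincare_eq} gives $\norm{F_2}_{-1}^2\ll_\eps R^{d-2}$.

For $F_3$, Taylor's formula gives
\begin{equation*}
    F_3(y)=\nabla\chi(y)\cdot b(y)+O_\eps\left(\int\min\left\{\frac{|x-y|}{R},\frac{|x-y|^2}{R^2}\right\}\dd q_y(x)\right).
\end{equation*}
By dominated convergence, the error has expected squared $L^2$ norm $o(R^{d-2})$, and hence expected squared seminorm $o(R^d)$. For the main term, divide $\Pi$ into $K^d$ congruent parallelepipeds, with $K$ fixed. On each of them $\nabla\chi$ has size $O_\eps(1/R)$ and oscillation $O_\eps(1/(KR))$, while the average of $b$ tends to zero in $L^2$. The average of $\nabla\chi\cdot b$ over each piece is thus $(O_\eps(1/K)+o(1))/R$ in $L^2$. Apply the Poincar\'e inequality on $\Pi$ to these averages, and \eqref{poincare_eq} at scale $R/K$ to what remains. This gives
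\begin{equation*}
    \E\norm{\nabla\chi\cdot b}_{-1}^2\leq\left(O_\eps(K^{-2})+o(1)\right)R^d.
\end{equation*}
Since $K$ is arbitrary, $\E\norm{F_3}_{-1}^2=o(R^d)$.

On the event $\kappa\geq1/2$, inequality \eqref{peyre_eq} now moves our measure to $\kappa\Leb|_\Pi$ at expected cost $(O(\eps)+o(1))R^d$. The complementary event has probability $O(R^{1-d})$ by Chebyshev's inequality, and on it any coupling costs $O(R^{d+2})$. Its contribution is $O(R^3)=o(R^d)$. The triangle inequality gives
\begin{equation*}
    \mathcal W(\Pi)^{1/2}\leq(c_d+O(\eps))^{1/2}+O(\sqrt\eps)+o(1),
\end{equation*}
and $\eps$ is arbitrary.
\end{proof}

\subsection{The proof of Theorem \ref{high_thm}}

Fix $\eps>0$ and a large $R$, and choose $k$ with $R\leq2^{-k}/\ell<2R$. Consider any sequence of cells $Q\in\mathcal D_k$ as $T\to\infty$. Along a subsequence, $Q$ converges in normal coordinates on $M_T$ to a parallelepiped $\Pi$ as in Lemma \ref{box_lemma}, with $A$ in a compact set depending only on the maps $\psi_a$.

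The cost of moving $\eta_T|_Q$ to the multiple of $\vol_T|_Q$ with the same mass is $O(R^2\eta_T(Q))$. By Lemma \ref{poisson_lemma} it is uniformly integrable, and it converges in distribution to the corresponding cost for $\eta|_\Pi$, since $\eta(\partial\Pi)=0$ almost surely. Its mean, divided by $\vol_T(Q)$, therefore tends to $\mathcal W(\Pi)$. For large $R$ we have $\mathcal W(\Pi)\leq c_d+\eps$ by Lemma \ref{box_lemma}.

The sequence of cells was arbitrary, so the resulting upper bound is uniform in $Q$. Subadditivity gives $\ell^{-2}\,\E W_2(\mu_T,h_km)^2\leq c_d+\eps+o(1)$. Together with Lemma \ref{coarse_lemma}, this yields
\begin{equation*}
    \limsup_{T\to\infty}\,(\E Y_T)^{1/2}\leq(c_d+\eps)^{1/2}+O\bigl(R^{\frac{3-d}{2}}\bigr).
\end{equation*}
Hence $\limsup\E Y_T\leq c_d$.

Lemma \ref{lower_lemma} shows that $\P(Y_T\leq c_d-\eps)\to0$ for every $\eps>0$. As $Y_T\geq0$, it follows that $\E(c_d-Y_T)_+\to0$. Therefore
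\begin{equation*}
    \E|Y_T-c_d|=\E(Y_T-c_d)+2\,\E(c_d-Y_T)_+\longrightarrow0. \qed
\end{equation*}

\section{Transport for closed geodesics}

Put $b_T:=V\log T/(4\pi T)$ if $d=3$, and $b_T:=c_d(V/T)^{2/(d-1)}$ if $d\geq4$.

\begin{theorem}\label{closed_thm}
    Suppose that $M$ has constant curvature $-1$ and $d\geq3$, and let $\eps>0$. As $T\to\infty$, a proportion $1-o(1)$ of the primitive closed geodesics $\mathcal C$ of length $L\leq T$ satisfy
    \begin{equation}\label{closed_eq}
        \left|W_2(\mu_{\mathcal C},m)^2-b_L\right|\leq\eps b_L.
    \end{equation}
\end{theorem}

\begin{proof}
Fix a small $\delta>0$. On each primitive oriented closed geodesic with length in $[T,T+\delta]$, mark $\lfloor T\rfloor$ unit tangent vectors at least one unit of time apart. To a marked vector $w$ attach the Bowen ball $\mathcal B(w)$, consisting of the $v\in SM$ such that $g_tv$ is within $\delta$ of $g_tw$ for $0\leq t\leq T$. The volume lemma \cite{BR} gives $\P(\mathcal B(w))\gg_\delta e^{-(d-1)T}$.

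These balls are disjoint. Indeed, if $\mathcal B(w)$ meets $\mathcal B(w')$, then the two closed geodesics stay $O(\delta)$-close for a full period. Their lifts through nearby lifts of $w$ and $w'$ are then axes of the same deck transformation, and so coincide. Thus $w'=g_\tau w$ with $\tau=O(\delta)$, which forces $w'=w$.

Let $v\in\mathcal B(w)$, with $w$ tangent to $\mathcal C$. By the local product structure, there is $\tau=O(\delta)$ such that $g_tv$ is within $O(e^{-\min(t,T-t)})$ of $g_{t+\tau}w$ for $0\leq t\leq T$. Couple the two curves by time, and move the remaining mass $O(1/T)$ arbitrarily. This gives
\begin{equation*}
    W_2(\mu_T,\mu_{\mathcal C})^2\ll1/T=o(b_T).
\end{equation*}
So if $\mathcal C$ violates \eqref{closed_eq} and $T$ is large, then $|W_2(\mu_T,m)^2-b_T|>\eps b_T/2$ on each of its $\lfloor T\rfloor$ Bowen balls. That event has probability $o(1)$ by Theorems \ref{low_thm} and \ref{high_thm}. The number of such $\mathcal C$ with length in $[T,T+\delta]$ is therefore $o(e^{(d-1)T}/T)$.

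Summing over windows gives the same bound for all lengths up to $T$. By the prime geodesic theorem \cite{Mar}, the total number of primitive oriented closed geodesics of length at most $T$ is asymptotic to $e^{(d-1)T}/((d-1)T)$. The theorem follows, and with it Corollary \ref{main_cor}.
\end{proof}

\section{Limitations and connections to arithmetic families}

The constant $c_d$ is given by a variational problem, and we do not know its value. The compactness argument in Lemma \ref{lower_lemma} also gives no rate of convergence in Theorem \ref{high_thm}.

Theorem \ref{closed_thm} does not cover surfaces. There the cost $O(1/T)$ of closing up a segment has the same order as the main term, and the limit is not a constant. In variable curvature, typical closed geodesics follow the measure of maximal entropy. Their limit need not be $m$, and Lemma \ref{return_lemma} is specific to the Liouville measure.

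One may ask the same question for the closed geodesics of a single discriminant on the modular surface. The proof of Theorem \ref{low_thm} shows that for a random geodesic on a surface, the distance is governed by the first few eigenfunctions. In the arithmetic family, the squared periods of these eigenfunctions are expressed by central values of $L$-functions, while the variance asymptotics of \cite{dF} concern very small balls. Our arguments give no information about those individual values.

\end{document}
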